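\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\Z{{\mathbf Z}}
\newcommand\R{{\mathbf R}}
\newcommand\E{{\mathbf E}}
\newcommand\M{{\mathbf M}}
\newcommand\m{{\mathbf m}}
\newcommand\cc{{\mathbf c}}
\newcommand\D{{\mathcal D}}
\newcommand\F{{\mathcal F}}
\newcommand\CC{{\mathcal C}}
\newcommand\PP{{\mathcal P}}
\newcommand\eps{\varepsilon}
\newcommand\cl{\operatorname{cl}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Polynomial progressions in sparse sets of primes]{Sparse sets of primes contain arbitrarily long polynomial progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

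\begin{abstract}
Let $P_1,\ldots,P_k\in\Z[\m]$ be any polynomials vanishing at the origin. We show that there is $c>0$ such that, for large $N$, every set of relative density at least $\exp(-(\log\log N)^c)$ in the primes up to $N$ contains a progression $x+P_1(m),\ldots,x+P_k(m)$ with $1\le m\le x^{o(1)}$. In particular, every set of primes whose reciprocals have divergent sum contains such progressions. The same density bound holds in the integers. The proof is a density increment on boxes in $\Z[t]$. Its main ingredients are a structure theorem for dual functions that is quasipolynomial in the dimension of the box, and a sieve that stays pseudorandom on adaptively chosen boxes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Szemer\'edi \cite{sz} showed in 1975 that a dense set of integers contains arithmetic progressions of every length. Soon afterwards Furstenberg \cite{fu} and S\'ark\"ozy \cite{sa} found square differences in every such set. Both results are contained in the following theorem of Bergelson and Leibman, which we state in finite form. We write $[N]:=\{1,\ldots,\lfloor N\rfloor\}$.

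\begin{theorem}[Polynomial Szemer\'edi theorem \cite{bl}]\label{BL}
Let $\vec P_1,\ldots,\vec P_k\in\Z[\m]^d$ vanish at $0$, and let $\delta>0$. For $N$ large enough, every subset of $[N]^d$ of density at least $\delta$ contains $\vec x+\vec P_1(m),\ldots,\vec x+\vec P_k(m)$ for some $\vec x\in\Z^d$ and $m\ge1$.
\end{theorem}

Green and Tao \cite{gt} carried Szemer\'edi's theorem over to the set $\PP$ of primes. Tao and Ziegler then did the same for the case $d=1$ of Theorem \ref{BL}.

\begin{theorem}[Dense sets of primes \cite{tz}]\label{TZ}
Let $P_1,\ldots,P_k\in\Z[\m]$ vanish at $0$. Every set of positive relative upper density in $\PP$ contains infinitely many progressions $x+P_1(m),\ldots,x+P_k(m)$ with $1\le m\le x^{o(1)}$.
\end{theorem}

The step was later reduced to a power of $\log x$ in \cite{tz2}. Here we are concerned with the density, for which neither theorem supplies a rate.

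In the integers, rates have been obtained for special families. For arithmetic progressions, the bound $(\log\log N)^{-c}$ of Gowers \cite{go} was improved to $\exp(-(\log\log N)^c)$ by Leng, Sah and Sawhney \cite{lss2}, and a quasipolynomial bound has been announced in \cite{oa}. Prendiville \cite{pr} treated homogeneous polynomials of one degree, and Altman and Sawhney \cite{as} treated multiples of one polynomial. Polynomials of distinct degrees were handled by Peluse \cite{pe}, following \cite{pp}; for these Shao and Wang \cite{sw} reached $(\log N)^{-c}$. Bychawski, G{\l}owacki and Spyrydonov \cite{bgs} recently obtained $\exp(-(\log\log\log N)^c)$ for $x,x+m,x+2m,x+m^3$, and they single out $x,x+m,x+2m,x+m^2$ as an open case. In the primes, transference has given relative density $\exp(-(\log\log\log N)^c)$ for arithmetic progressions of general length, by work of Ter\"av\"ainen and Wang \cite{tw}.

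Our main result applies to every family allowed in Theorem \ref{TZ}.

\begin{theorem}[Sparse sets of primes]\label{main}
Let $P_1,\ldots,P_k\in\Z[\m]$ vanish at $0$. There is $c>0$ such that the following holds for all large $N$. If $A\subset\PP\cap[N]$ and
$$|A|\ge \exp(-(\log\log N)^c)\,|\PP\cap[N]|,$$
then $A\cap(\sqrt N,N]$ contains a progression $x+P_1(m),\ldots,x+P_k(m)$ with
\begin{equation}\label{step}
1\le m\le \exp\exp\sqrt{\log\log N}.
\end{equation}
\end{theorem}

Since $\int^\infty \exp(-(\log\log u)^c)\,du/(u\log u)$ converges, partial summation gives the following.

\begin{corollary}[Divergent reciprocal sum]
If $A\subset\PP$ and $\sum_{p\in A}1/p=\infty$, then $A$ contains infinitely many progressions $x+P_1(m),\ldots,x+P_k(m)$ with $1\le m\le x^{o(1)}$, for any $P_1,\ldots,P_k\in\Z[\m]$ vanishing at $0$.
\end{corollary}

The same proof gives a bound in the integers.

\begin{theorem}[Sparse sets of integers]\label{int}
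Let $P_1,\ldots,P_k\in\Z[\m]$ vanish at $0$. There is $c>0$ such that, for all large $N$, every $A\subset[N]$ with $|A|\ge N\exp(-(\log\log N)^c)$ contains a progression $x+P_1(m),\ldots,x+P_k(m)$ obeying \eqref{step}.
\end{theorem}

\begin{remark}
We know of no published bound of this kind for general families, in either setting. Some of the special results above are stronger in their own cases, and at fixed density \cite{tz2} gives a shorter step. One would ultimately like the polynomial form of Erd\H{o}s's conjecture: every set of \emph{integers} with divergent reciprocal sum contains every polynomial progression. We do not prove this, nor a bound $(\log N)^{-c}$. Each of the roughly $\log(1/\delta)$ rounds of our iteration at density $\delta$ divides the logarithm of the scale by a factor quasipolynomial in $1/\delta$.
\end{remark}

We now describe the proof. Passing to a progression of step $q$ replaces $P_i(\m)$ by $P_i(q\m)/q$, whose coefficients are usually too large for the argument to continue. We therefore increase the density on sets of the form
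$$\{x+a_1r+a_2r^2+\cdots+a_er^e: a_1,\ldots,a_e\in[H]\},$$
which are images of boxes in $\Z[t]$ under $t\mapsto r$. The substitution $t\mapsto qt$ is a ring homomorphism, so the pattern never changes. The price is that each round reduces the dimension $e$ by a large factor, so $e$ must start out large.

Applied directly in dimension $e$, the inverse theorem for the Gowers norms loses a factor $\exp(e^{O(1)})$, which is too much. We avoid this loss as follows. A dual function in $e$ variables is an average of products of functions that each omit a fixed proportion of the variables. We arrange for these factors to be built from dual functions again, by solving a variational problem. After $O(\log e)$ steps only boundedly many variables remain, and only then do we use the inverse theorem.

For the primes, a single transference at the outset would cost another logarithm, as in \cite{tw}. Instead we keep a sieve majorant throughout the iteration. Its pseudorandomness on the boxes that we visit follows from correlations whose order grows by a constant factor in each round. The sieve loses density in proportion to that order, so each round must gain a larger constant factor. Theorem \ref{BL}, used at one fixed density, provides this gain.

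\section{Notation and choice of parameters}\label{notation}

We may assume that $k\ge2$ and that the $P_i$ are distinct. Let $d$ be their largest degree. Implied constants may depend on the $P_i$, and $N$ is always large. Functions are real-valued unless stated otherwise. We write $\E$ for averages, $u_+:=\max(u,0)$, and $\cl(u):=\max(-1,\min(u,1))$.

The \emph{height} of a polynomial is the largest magnitude of a coefficient. Let $V_e\cong\Z^e$ be the group of polynomials $a_1t+\cdots+a_et^e$ with integer coefficients, and let $B(e,H)$ be the subset with all $a_i\in[H]$.

\subsection{Parameters}
The following constants depend only on the $P_i$, and are chosen in the order listed.
\begin{itemize}
\item The order $s\ge2$ of the Gowers norms comes from Proposition \ref{gvn}, and depends only on $k$ and $d$.
\item Each round has $\ell:=s^2+1$ levels and gains a factor $K:=2^{\ell+3}$.
\item Write $P_i=\sum_l c_{il}\m^l$. The integer $N_0$ is large enough for Theorem \ref{BL} with $\vec P_i=(c_{il}\m^l)_{l\in[d]}$ and density $1/(8K)$.
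\item The integers $C_0$, $C_1$, $C_2$ are large enough for Proposition \ref{gvn}, Lemma \ref{orth} and Theorem \ref{major} respectively.
\item Finally $c>0$ is small. Implied constants do not depend on it.
\end{itemize}
Put
\begin{gather*}
\delta:=\exp(-(\log\log N)^c),\qquad L:=\lceil\exp((\log\log N)^{1/4})\rceil,\qquad Y:=(\log N)^{C_2},\\
J:=\lceil\log_2(1/\delta)\rceil,\qquad j_*:=\ell J,\qquad \alpha_0:=4K^{-J},\qquad \eps:=\alpha_0^{k2^k}.
\end{gather*}
Thus $1/\eps\le\delta^{-O(1)}=Y^{o(1)}$. As $c$ is small, each quantity $\exp((\log\frac1\delta)^{O(1)})$ that we meet is $L^{o(1)}$. A quantity is \emph{negligible} if it is $O(2^{-c'L})$ for some constant $c'>0$. This property survives multiplication by $2^{o(L)}$, and in particular by $Y^{O(1)}$.

Let $\CC(Z)$ be the set of nonzero elements of $V_{C_0}$ of height at most $Z$, and put
$$\tau:=\prod_{v\in\CC(\eps^{-4C_0})}v^2,\qquad \Delta:=\deg\tau\le\delta^{-O(1)}.$$
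For $0\le j\le j_*$ define the dimensions and scales
$$e_j:=\Delta(d\Delta)^{J-\lceil j/\ell\rceil},\qquad H_j:=4^{L^{1+3(j_*-j)}}.$$
Then $e_j=L^{o(1)}$, $H_j=H_{j+1}^{L^3}$, and $\tau^i$ has height $2^{o(L)}$ for $i\le e_0$.

For $j<j_*$, the \emph{substitutions of level $j$} are as follows. If $\ell\mid j$, the only one is $\sigma=\tau$. Otherwise they are $\sigma=qt$ with $q\in[H_{j+1}^L]$. In both cases
\begin{equation}\label{nest}
a\in V_{e_{j+1}}\text{ of height}\le 2H_{j+1}\quad\Longrightarrow\quad a\circ\sigma\in V_{e_j}\text{ of height}\le H_j^{1/2}.
\end{equation}

\begin{definition}[Cells]
The only \emph{generator} of level $0$ is $2^L$. The generators of level $j+1$ are the integers $\sigma(r)$, where $r$ is a generator and $\sigma$ a substitution of level $j$. A \emph{cell} of level $j$ is a pair $\cc=(x,r)$, with $x\in\Z$ and $r$ a generator of level $j$. We write
$$\E_\cc F:=\E_{a\in B_j}F(x+a(r)),\qquad B_j:=B(e_j,H_j).$$
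The \emph{$\sigma$-children} of $\cc$ are the cells $(x+a(r),\sigma(r))$ of level $j+1$, indexed by $a\in B_j$.
\end{definition}

A nonzero integer polynomial of height $2^{o(L)}$ has no root as large as $2^L$. Hence $\sigma(r)$ is always a positive multiple of $r$. Iterating \eqref{nest} shows that
\begin{equation}\label{size}
|a(r)|\le H_0^2\le\exp\exp\sqrt{\log\log N}
\end{equation}
whenever $r$ has level $j$ and $a\in V_{e_j}$ has height at most $2H_j$.

\subsection{Gowers norms and dual functions}
Let $X$ be a finite abelian group, with $\langle F,G\rangle:=\E_XFG$, and let $\rho$ be a probability measure on $X$. Draw $h_i^{(0)},h_i^{(1)}$, $i\in[s]$, independently from $\rho$, and put $h:=h^{(1)}-h^{(0)}$. Define
\begin{align*}
\|F\|_\rho^{2^s}&:=\E_{x\in X}\E\prod_{\omega\in\{0,1\}^s}F\Big(x+\sum_ih_i^{(\omega_i)}\Big),\\
\D_\rho F(x)&:=\E\prod_{\omega\in\{0,1\}^s\setminus\{0\}}F(x+\omega\cdot h).
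\end{align*}
Then $\|F\|_\rho^{2^s}=\langle F,\D_\rho F\rangle$. A \emph{cylinder product} in several variables is a product of $1$-bounded functions, each independent of at least one variable.

We use the following standard consequences of the Cauchy--Schwarz--Gowers inequality \cite[Appendix B]{lin}. The quantity $\|\cdot\|_\rho$ is a seminorm, and for $1$-bounded $F,G$ we have
\begin{equation}\label{cont}
\|\D_\rho F-\D_\rho G\|_{L^1}\le2^s\|F-G\|_\rho.
\end{equation}
If each $b_x$ is an average of cylinder products, then
\begin{equation}\label{cs}
|\E_x\E_{h_1,\ldots,h_s\sim\rho}F(x+h_1+\cdots+h_s)\,b_x(h_1,\ldots,h_s)|\le\|F\|_\rho.
\end{equation}
The seminorm property and \eqref{cs} remain valid for any distribution of $x$ and any number of independent variables $h_i$, each with its own distribution.

Finally, suppose that $\rho$ is within $\zeta$ in total variation of its translates by $v_1,\ldots,v_s$. For $1$-bounded $F$, replacing $h_i$ by $h_i-v_i$ gives
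\begin{equation}\label{shift}
\D_\rho F(x+v_1+\cdots+v_s)=\E\prod_{\omega\ne0}F\Big(x+\omega\cdot h+\sum_{i:\,\omega_i=0}v_i\Big)+O(\zeta).
\end{equation}
The main term is an average of cylinder products in $v_1,\ldots,v_s$.

\section{The three components of the proof}

\subsection{Structure of dual functions}
We use the terminology of \cite{lss} for nilmanifolds. A \emph{$D$-nilsequence} on $\Z^e$ is a function $y\mapsto F(g(y)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold of degree at most $s-1$, of dimension and complexity at most $D$, the map $g:\Z^e\to G$ is polynomial, and $F:G/\Gamma\to[-1,1]$ is $D$-Lipschitz. After rescaling and taking a real or imaginary part, \cite[Theorem 1.2]{lss} gives the following.

\begin{theorem}[Inverse theorem of Leng, Sah and Sawhney]\label{LSS}
Let $0<\eta<1/10$, and let $\theta:[N']\to[-1,1]$ satisfy $\|\theta\|_{U^s[N']}\ge\eta$. Then $\E_{[N']}\theta\chi\ge1/D$ for some $D$-nilsequence $\chi$, where $D=\exp((\log\frac1\eta)^{O_s(1)})$.
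\end{theorem}

A \emph{nilfunction of size $D$} is a function $\Theta(\chi_1,\ldots,\chi_n)$, where $n\le D$, the $\chi_i$ are $D$-nilsequences, and $\Theta:[-1,1]^n\to[-1,1]$ is $D$-Lipschitz for the supremum norm.

\begin{theorem}[Structure theorem in high dimension]\label{struct}
Let $\iota:\Z^e\to X$ be a homomorphism to a finite abelian group, and let $0<\eta<1/10$. Put $D:=\exp((\log(e/\eta))^C)$, with $C$ large in terms of $s$ alone. Let $H\ge D$ be an integer, and let $\rho$ be the image under $\iota$ of the uniform measure on $[H^2]^e$. For every $1$-bounded $F$ on $X$ there are nilfunctions $\Psi_z$, $z\in X$, of size $D$ such that
$$\E_{z\in X}\E_{y\in[H]^e}|\D_\rho F(z+\iota y)-\Psi_z(y)|\le\eta.$$
\end{theorem}

This is proved in Section \ref{struct-sec}.

\subsection{The density increment}
Let $\nu:\Z\to[0,Y]$, and put $\CC^*:=\CC(Y^{C_1})\cup\{\tau\}$. For a cell $\cc=(x,r)$ of level $j$ and $v,v'\in\CC^*$, define a seminorm by
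$$\|F\|_{\cc;v,v'}^{4^s}:=\E_{a\in B_j}\E\prod_{\omega\in\{0,1\}^{2s}}F\Big(x+a(r)+v(r)\sum_{i\le s}n_i^{(\omega_i)}+v'(r)\sum_{i>s}n_i^{(\omega_i)}\Big),$$
where the $n_i^{(0)},n_i^{(1)}$, $i\in[2s]$, are independent and uniform in $[2^L]$.

\begin{definition}[Uniform and good cells]
A cell $\cc$ is \emph{uniform} if $\|\nu-1\|_{\cc;v,v'}\le Y^{-C_1}$ for all $v,v'\in\CC^*$. A cell of level $j_*$ is \emph{good} if it is uniform. A cell of level $j<j_*$ is \emph{good} if it is uniform and, for every substitution $\sigma$ of level $j$, all but a proportion at most $Y^{-2}$ of its $\sigma$-children are good.
\end{definition}

Translation by $nv$, with $n\ll2^L$ and $v\in\CC^*$, changes a negligible proportion of $B_j$. So \eqref{cs} shows that
\begin{equation}\label{mass}
\E_\cc\nu=1+O(Y^{-C_1})\quad\text{for every uniform cell }\cc.
\end{equation}

\begin{theorem}[Density increment]\label{incr}
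Let $0\le f\le\nu$, and suppose that the support of $f$ contains no progression $x+P_1(m),\ldots,x+P_k(m)$ with $1\le m\le H_0^2$. Let $\cc$ be a good cell of level $j<j_*$, where $\ell\mid j$, and suppose that $\alpha:=\E_\cc f\ge\alpha_0$. Then some good cell $\cc'$ of level $j+\ell$ has $\E_{\cc'}f\ge K\alpha$.
\end{theorem}

The proof occupies Sections \ref{gvn-sec}--\ref{incr-sec}.

\subsection{The majorant}
The last component is proved in Section \ref{sieve-sec}.

\begin{theorem}[Existence of a majorant]\label{major}
There is $\nu:\Z\to[0,Y]$ with the following properties. It takes a constant value $\beta\ge\delta2^{-j_*}\log N$ on the primes above $\sqrt N$. The cell $(x,2^L)$ of level $0$ is good for all but at most $Y^{-2}N$ values of $x\in[N]$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{int}]
Suppose that $A':=A\cap(\sqrt N,N]$ has no progression obeying \eqref{step}. For Theorem \ref{main}, take $\nu$ and $\beta$ from Theorem \ref{major}. For Theorem \ref{int}, take $\nu=\beta=1$, so that every cell is good. Put $f:=\beta1_{A'}$. In both cases, by \eqref{size},
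$$\E_{x\in[N]}\E_{(x,2^L)}f=\beta|A'|/N\ge\tfrac12\delta^22^{-j_*}\ge2\alpha_0.$$
Cells that are not good contribute at most $1/Y\le\alpha_0$. So $f$ has mean at least $\alpha_0$ on some good cell of level $0$. After $J$ applications of Theorem \ref{incr}, it has mean at least $K^J\alpha_0=4$ on a good cell. This contradicts \eqref{mass}.
\end{proof}

\section{Proof of the structure theorem}\label{struct-sec}

We use the notation of Theorem \ref{struct} and write $\D=\D_\rho$. Constants in this section depend only on $s$. The first lemma replaces any bounded function by a truncated dual function. A related variational argument appears in work of Host and Kra \cite{hk}.

\begin{lemma}[Regularization]\label{reg}
Let $F$ be $1$-bounded, let $0<\gamma<1$, and put $\lambda:=(2/\gamma)^{2^s}$. There is a $1$-bounded $G$ with
$$\|F-G\|_\rho\le\gamma,\qquad G=\cl(\lambda\D(F-G)).$$
\end{lemma}

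\begin{proof}
Choose a $1$-bounded $G$ minimizing $\frac12\|G\|_{L^2}^2+2^{-s}\lambda\|F-G\|_\rho^{2^s}$. Comparison with $G=F$ gives the first claim. The gradient of the functional is $G-\lambda\D(F-G)$. At the minimum it vanishes where $|G|<1$, is nonpositive where $G=1$, and is nonnegative where $G=-1$. This is the second claim.
\end{proof}

For $S\subset[e]$, regard $\Z^S$ as a coordinate subgroup of $\Z^e$. Call a function $R$ on $X$ \emph{$(\gamma,D')$-approximable on $S$} if, for \emph{every} $z\in X$, the function $y\mapsto R(z+\iota y)$ is within $\gamma$ in $L^1([H]^S)$ of a nilfunction of size $D'$.

\begin{lemma}[Bounded dimension]\label{base}
Let $R$ be $1$-bounded, $|S|\le s$, $0<\gamma<1/10$, and let $H\gamma$ exceed a large constant. Then $\D R$ is $(\gamma,\exp((\log\frac1\gamma)^{O(1)}))$-approximable on $S$.
\end{lemma}

\begin{proof}
We may assume $S\neq\emptyset$. Fix $z$ and put $R_z(y):=\D R(z+\iota y)$. Suppose that $\theta:[H]^S\to[-1,1]$, extended by zero, has $\E_{[H]^S}\theta R_z\ge\gamma/2$. Each $y\in[H]^S$ has the same number of representations $y_1+\cdots+y_s$ with $y_1\in[-sH,sH]^S$ and $y_2,\ldots,y_s\in[H]^S$. By \eqref{shift}, some cylinder product $b$ supported on this range satisfies
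$$\sum_{y_1,\ldots,y_s}\theta(y_1+\cdots+y_s)b(y_1,\ldots,y_s)\gg\gamma H^{s|S|}.$$
Read the coordinates as digits in base $5sH$, and put $N':=(5sH)^{|S|}$. This homomorphism $\Z^S\to\Z$ sends $[H]^S$ into $[N']$, and it is injective on $[-2sH,2sH]^S$ even modulo $2^sN'$. By \eqref{cs} in $\Z/2^sN'\Z$, the image of $\theta$ has $U^s[N']$ norm $\gg\gamma$. Theorem \ref{LSS}, pulled back to $\Z^S$, gives a $D'$-nilsequence $\chi$ with $\E\theta\chi\ge1/D'$, where $D'=\exp((\log\frac1\gamma)^{O(1)})$.

Thus every $1$-bounded $\theta$ obeys $\E\theta R_z\le\gamma/2+D'\sup_\chi\E\theta\chi$. By the minimax theorem, $R_z$ is within $3\gamma/4$ in $L^1$ of $D'$ times a convex combination of $D'$-nilsequences. Sample $O((D'/\gamma)^2)$ terms of this combination at random, and apply $\cl$.
\end{proof}

\begin{lemma}[Reducing the dimension]\label{split}
Let $R$ be $1$-bounded, $|S|>s$, $0<\gamma<1$ and $H\ge e/\gamma$. If $R$ is $(\gamma,D')$-approximable on every set of size at most $(1-\frac1{2s})|S|$, then $\D R$ is $(O(\gamma),O(D'/\gamma^2))$-approximable on $S$.
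\end{lemma}

\begin{proof}
Split $S$ into blocks $S_1,\ldots,S_s$, each of size at least $|S|/2s$. Let $S_\omega$ be the union of the $S_i$ with $\omega_i=0$, and let subscripts denote coordinate projections. By \eqref{shift}, for $y\in[H]^S$,
$$\D R(z+\iota y)=\E_h\prod_{\omega\ne0}R(z+\omega\cdot h+\iota y_{S_\omega})+O(\gamma).$$
For each $h$ and $\omega$, replace the factor by its approximating nilfunction on $S_\omega$. This costs $O(\gamma)$ in $L^1$. Replacing the average over $h$ by an average over $\lceil\gamma^{-2}\rceil$ random samples costs at most $\gamma$ more in expectation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{struct}]
Let $n:=\lceil4s\log(2e)\rceil$, so that $(1+\frac1{2s})^n\ge e$. Start from $G_0:=F$ and apply Lemma \ref{reg} repeatedly, with $\gamma=\eta/(2^{s+1}(n+1))$. We obtain $1$-bounded functions with
\begin{equation}\label{self}
G_l=\cl(\lambda\D(G_{l-1}-G_l))\qquad(1\le l\le n+1),
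\end{equation}
where $\lambda\le(n/\eta)^{O(1)}$. By \eqref{cont}, $\|\D F-\D G_{n+1}\|_{L^1}\le\eta/2$.

Let $C'$ be a large constant, put $\eta_*:=\frac12\eta(C'\lambda)^{-n-2}$, and let $D_*$ be the size given by Lemma \ref{base} at accuracy $\eta_*$. We claim that for $0\le i\le n$, each $G_l$ with $l>i$ is
$$\big((C'\lambda)^{i+1}\eta_*,\ (C'\lambda/\eta_*^2)^{i+1}D_*\big)\text{-approximable on all $S$ with }|S|\le s(1+\tfrac1{2s})^i.$$
For $|S|\le s$, and so for $i=0$, this follows from \eqref{self} and Lemma \ref{base}. Suppose that the claim holds for $i$, and let $l>i+1$. It then applies to both $G_{l-1}$ and $G_l$. Lemma \ref{split} with $R=(G_{l-1}-G_l)/2$, followed by \eqref{self}, gives the claim for $i+1$.

One more application of Lemma \ref{split}, or of Lemma \ref{base} if $e\le s$, approximates $\D G_{n+1}$ on $[e]$ to within $\eta/2$. The logarithms of $1/\eta_*$ and of all the sizes are at most $(\log(e/\eta))^{O(1)}$. So the hypotheses on $H$ hold, and the theorem follows.
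\end{proof}

\section{A generalized von Neumann theorem over $\Z[t]$}\label{gvn-sec}

In Sections \ref{gvn-sec}--\ref{incr-sec} we fix $j<j_*$ with $\ell\mid j$, and write
$$e:=e_{j+1}=\cdots=e_{j+\ell},\qquad H:=H_{j+1},\qquad X:=V_{e_j}/H_jV_{e_j}.$$
Define $\iota:V_e\to V_{e_j/d}$ by $\iota y:=y\circ\tau$. Let $\rho$ be the image in $X$ of the uniform measure on $B(e,H^2)$ under $\iota$. For functions on $X$ put
$$\Lambda(F_1,\ldots,F_k):=\E_{z\in X}\E_{n\in[N_0]}\E_{m\in B(e_j/d,H^4)}\prod_{i=1}^kF_i(z+P_i(nm)).$$
Fixing $1$-bounded functions in all slots but one gives a functional $\langle\cdot,\phi\rangle$ of the remaining slot. Let $\F$ be the convex hull of all these functions $\phi$. It is a compact symmetric set of $1$-bounded functions, and it contains $1$.

\begin{proposition}[Generalized von Neumann theorem]\label{gvn}
Let $F$ be $1$-bounded, and suppose that $|\langle F,\phi\rangle|\ge\eta$ for some $\phi\in\F$, where $2^{-\sqrt L}\le\eta\le1/2$. Then there is $v\in\CC(\eta^{-C_0})$ such that $\|F\|_{\rho'}\ge\eta^{C_0}$ for every probability measure $\rho'$ supported on elements $vb\in V_{e_j/d}$ with $b\in\Z[t]$ of height at most $H^3$.
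\end{proposition}

\begin{proof}
We use Bergelson's PET induction \cite{be}, as in \cite[Section 5]{tz}. Degrees refer to $\m$ unless stated otherwise. A \emph{system} is a set of at least two polynomials in $\Z[t][\m]$ of degree at most $d$, mapping $V_{e_j/d}$ into $V_{e_j}$, with no two differing by a constant. It has a distinguished member $R_1$, and an origin $R_0$ chosen to maximize $\deg(R_1-R_0)$. No two members then have a difference of larger degree.

The \emph{weight} of a system is $(w_d,\ldots,w_1)$, where $w_i$ counts the distinct leading terms of degree $i$ among the $R-R_0$. Weights are ordered lexicographically. The system is \emph{$\gamma$-large} if
$$\Big|\E_{z,m}\prod_RF_R(z+R(m))\Big|\ge\gamma$$
for some $1$-bounded functions $F_R$ with $F_{R_1}=F$. By hypothesis, $\{P_i(n\m)\}_{i\in[k]}$ is $\eta$-large for some $n\in[N_0]$ and some distinguished member.

Take a $\gamma$-large system of bounded size, with $\gamma\ge\eta^{O(1)}$. By translating $z$ we may assume $R_0=0$. Suppose that $\deg R_1\ge2$, and let $Z$ be a large constant times $\gamma^{-2}$. Shifting $m$ by $ht$, with $h\in[Z]$, has a negligible effect. Cauchy--Schwarz therefore gives
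$$\E_{h,h'\in[Z]}\E_{z,m}\prod_{R\ne0}F_R(z+R(m+ht))F_R(z+R(m+h't))\ge\gamma^2/2.$$
For given $R$ and $h'$, at most one $h$ makes $R_1(\m+ht)-R(\m+h't)$ constant. So we can fix $h,h'$ for which the inner average is at least $\gamma^2/4$ and $R_1(\m+ht)$ differs from every other polynomial present by a nonconstant. Merge the remaining polynomials that differ by constants, multiplying the corresponding translates of their functions. This gives a $\gamma^2/4$-large system of at most twice the size, with distinguished member $R_1(\m+ht)$.

We can choose its origin so that the weight drops. If all nonzero $R$ had the same leading term, then the largest degree of a difference has dropped. Otherwise take a nonzero $R$ of least degree whose leading term differs from that of $R_1$, and use $R(\m+ht)$ as the origin. This choice is allowed. It leaves $w_i$ unchanged for $i>\deg R$, and lowers $w_{\deg R}$ by one.

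Weights are well-ordered, and each pair (size, weight) has finitely many possible successors. By K\"onig's lemma, the number of steps is bounded in terms of $k$ and $d$ alone. After a translation, we end with an $\eta^{O(1)}$-large system
$$\{0,\ v_1\m+u_1,\ \ldots,\ v_{s'}\m+u_{s'}\}$$
whose distinguished member is $0$. Here $s'\le s$, for some $s\ge2$ depending only on $k,d$; this defines $s$. The $v_i\in\Z[t]$ are nonzero, of degree at most $d$ in $t$, and of height $\eta^{-O(1)}$.

Put $v:=tv_1\cdots v_{s'}$, and draw $h_1,\ldots,h_s$ from $\rho'$. Replace $z$ by $z+h_1+\cdots+h_s$, and $m$ by $m-\sum_{i\le s'}h_i/v_i$. The second shift lies in $V_{e_j/d}$ and has height at most $\eta^{-O(1)}H^3$, so its effect is negligible. The factor belonging to $v_i\m+u_i$ is now independent of $h_i$, and \eqref{cs} finishes the proof.
\end{proof}

\section{Making nilfunctions constant}

A \emph{descent} is a random sequence $q_1,a_1,\ldots,q_{s^2},a_{s^2}$ of the following kind. Each $q_i\in[H_{j+i+1}^L]$ is determined by the earlier terms, and each $a_i$ is uniform in $B_{j+i}$ and independent of the earlier terms. The $i$th \emph{move} is the affine map $\pi_i(y):=a_i+y(q_it)$ of $V_e$, and we put $\pi:=\pi_1\circ\cdots\circ\pi_{s^2}$.

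By \eqref{nest}, $\pi_i$ sends polynomials of height at most $2H_{j+i+1}$ to polynomials of height at most $2H_{j+i}$. Also, given the earlier terms, it sends an independent uniform element of $B_{j+i+1}$ to an almost uniform element of $B_{j+i}$. Backward induction on $i$ shows that if $y$ is uniform in $B_{j+\ell}$, then
\begin{equation}\label{equi}
\pi(y)\text{ is uniform in }B_{j+1},\text{ up to a negligible error in total variation.}
\end{equation}

\begin{proposition}[Flattening]\label{flat}
Let $\Psi$ be a nilfunction on $V_e$ of size $D=L^{o(1)}$. There is a descent such that, for every outcome, $\Psi\circ\pi$ is constant on $B_{j+\ell}$ up to a negligible error.
\end{proposition}

The proof follows that of \cite[Lemma 2.1]{lss2}, where the induction along the filtration is credited to Green and Tao. We need a form of Schmidt's theorem \cite{sc} that is uniform in the degree. It is proved in Appendix \ref{app}.

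\begin{lemma}[Simultaneous recurrence]\label{schmidt}
Let $n,E\ge2$ and $0<\eta\le1/2$. Let $p_1,\ldots,p_n$ be real polynomials of degree at most $E$ that vanish at $0$. There is an integer $1\le q\le\eta^{-(nE)^{O(1)}}$ with $\|p_i(q)\|_{\R/\Z}\le\eta$ for all $i$. The implied constant is absolute.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{flat}]
After $i$ moves, we compose all functions with $\pi_1\circ\cdots\circ\pi_i$. At that stage, call a real polynomial in $y_1,\ldots,y_e$ \emph{flat} if it is negligibly close to a constant in $[0,1]$ on all $y$ of height at most $2H_{j+i+1}$. Later moves preserve flatness.

Consider at most $D^2$ real polynomials of degree at most $b$, where $1\le b\le s$. Move $i$ multiplies the coefficient of a monomial $y_1^{b_1}\cdots y_e^{b_e}$ of degree exactly $b$ by $q_i^{b_1+2b_2+\cdots+eb_e}$, whatever $a_i$ is. There are $L^{o(1)}$ such coefficients, and the exponents lie in $[se]$. By Lemma \ref{schmidt}, an admissible $q_i$ brings all the new coefficients within $H_{j+i+1}^{-s-1}$ of integers. Each polynomial is then the sum of an integer polynomial, a negligible one, and one of degree less than $b$. Hence within $s$ moves each becomes the sum of an integer polynomial and a flat one, both of degree at most $b$. Unused moves take $q_i=1$.

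We treat all the nilsequences $F(g(y)\Gamma)$ in $\Psi$ simultaneously, in stages $b=1,\ldots,s$ of $s$ moves each. At the start of stage $b$ we have a polynomial map $g_b$ with values in the $b$th group $G_b$ of the filtration, beginning with $g_1=g$. Let $X_l$ run over the Mal'cev basis vectors belonging to $G_b/G_{b+1}$. The corresponding coordinates of $g_b$ are real polynomials of degree at most $b$. After the stage, they have the form $\sigma_l+z_l$, with $\sigma_l$ flat and $z_l$ integral. Put
$$\xi_b:=\prod_l\exp(\sigma_lX_l),\qquad\gamma_b:=\prod_l\exp(z_lX_l),\qquad g_{b+1}:=\xi_b^{-1}g_b\gamma_b^{-1}.$$
Polynomial maps form a group \cite[Section 6]{orb}, so $g_{b+1}$ is polynomial. It takes values in $G_{b+1}$, and $\gamma_b$ takes values in $\Gamma$.

At the end $g\Gamma=\xi_1\cdots\xi_s\Gamma$, and the Mal'cev coordinates of $\xi_1\cdots\xi_s$ are the flat polynomials $\sigma_l$. On points with bounded coordinates, the metric is at most $\exp(D^{O(1)})=2^{o(L)}$ times the coordinate distance \cite[Lemma B.3]{le}. So each nilsequence, and hence $\Psi$, is constant up to a negligible error.
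\end{proof}

\section{Proof of the density increment}\label{incr-sec}

Let $f$, $\nu$, $\cc=(x,r)$ and $\alpha$ be as in Theorem \ref{incr}. Identify $X$ with $B_j$, and regard $f$ and $\nu$ as functions on $X$ through $a\mapsto x+a(r)$. By \eqref{mass}, $\alpha\le\E_X\nu\le2$.

Call $z\in B_j$ \emph{interior} if its coefficients lie between $H_j^{2/3}$ and $H_j-H_j^{2/3}$. All but a negligible proportion of $z$ are interior. Whenever we compare averages on $X$ with averages on $\Z$, the shifts involved have height $O(H_j^{1/2})$, so they cause no wraparound at interior points.

\subsection{Orthogonality to products of dual functions}
Call a function $\psi$ on $X$ \emph{$v$-cylindrical} if, for each $z$, the function $\psi(z+(n_1+\cdots+n_s)v)$ of $n_1,\ldots,n_s\in[2^L]$ is an average of cylinder products, up to a uniformly negligible error. Let $\psi$ be $v$-cylindrical and $\psi'$ be $v'$-cylindrical, where $v,v'\in\CC^*$. Inequality \eqref{cs} in $2s$ variables and the uniformity of $\cc$ give
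\begin{equation}\label{cyl}
\langle\nu-1,\psi\psi'\rangle\ll Y^{-C_1}.
\end{equation}

\begin{lemma}\label{orth}
Let $\phi\in\F$, and let $\phi'$ either lie in $\F$ or equal $\D_\rho F$ for a $1$-bounded $F$. Then $|\langle\nu-1,\phi\phi'\rangle|\le Y^{-4k}$.
\end{lemma}

\begin{proof}
Suppose not, and put $\theta:=(\nu-1)/Y$. The implied constants below do not depend on $C_1$ or $C_2$. Apply Proposition \ref{gvn} to $\theta\phi'$ to obtain $v\in\CC(Y^{O(1)})$, and take $\rho'$ uniform on $v\cdot[H]$. Then $\psi:=\D_{\rho'}(\theta\phi')$ obeys $\langle\theta\psi,\phi'\rangle\ge Y^{-O(1)}$, and it is $v$-cylindrical by \eqref{shift}.

If $\phi'=\D_\rho F$, then $\psi':=\phi'$ is $\tau$-cylindrical. Otherwise, the same argument applied to $\theta\psi$ replaces $\phi'$ by a $v'$-cylindrical $\psi'$, with $v'\in\CC(Y^{O(1)})$. In either case $\langle\theta,\psi\psi'\rangle\ge Y^{-O(1)}$. This contradicts \eqref{cyl} if $C_1$ is large.
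\end{proof}

\subsection{There is no bounded model}
The next proof uses the densification method of Conlon, Fox and Zhao \cite{cfz}.

\begin{lemma}\label{nomodel}
For each $g:X\to[0,K\alpha]$ there is $\phi\in\F$ with $\langle f-g,\phi\rangle>\eps$.
\end{lemma}

\begin{proof}
Suppose that this fails for $g$. Let $\kappa_i$ be the supremum of $|\Lambda|$ when one slot holds $f-g$, at most $i$ other slots hold $f$, and the rest hold $1$-bounded functions. Then $\kappa_0\le\eps$.

Take such a form in which some slot holds $f$, and write it as $\langle f,\phi\rangle$. Then $\|\phi\|_{L^1}\le\kappa_{i-1}$, and $\phi/(2Y)^{k-1}\in\F$. By Cauchy--Schwarz and Lemma \ref{orth},
$$\langle f,\phi\rangle^2\le2\langle\nu,\phi^2\rangle\le2\E\phi^2+O(1/Y).$$
Let $\phi^+$ be obtained from $\phi$ by replacing all $k-1$ inputs by $1+\nu$. Then $|\phi|\ll\phi^+$. Changing these inputs to $2$ one at a time, and using Lemma \ref{orth} with $\phi'=1$, we find that $\|\phi^+-2^{k-1}\|_{L^1}\ll Y^{-3k}$. Hence $\E\phi^2\ll\|\phi\|_{L^1}+1/Y$, and so $\kappa_i\ll\kappa_{i-1}+(\kappa_{i-1}+1/Y)^{1/2}$. It follows that $\kappa_{k-1}\ll\eps^{2^{1-k}}=\alpha_0^{2k}$. Telescoping gives
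\begin{equation}\label{count}
\Lambda(f,\ldots,f)=\Lambda(g,\ldots,g)+O(\alpha_0^{2k}).
\end{equation}

Since $1\in\F$, we have $\E g\ge\alpha/2$. Thus $S:=\{g\ge\alpha/4\}$ has density at least $1/(4K)$ in $X$. Fix $m$. For a proportion at least $1/(8K)$ of $z\in X$, the set
$$\{y\in[N_0]^d: z+y_1m+\cdots+y_dm^d\in S\}$$
has density at least $1/(8K)$. It therefore contains the points $y+(c_{il}n^l)_{l\in[d]}$, $i\in[k]$, for one of $O(1)$ pairs $(y,n)$. Here $n\in[N_0]$, since the $P_i$ are distinct. The images of these points in $S$ form a translate of $(P_i(nm))_{i\in[k]}$. Averaging gives $\Lambda(g,\ldots,g)\gg\alpha^k$.

On the other hand, a nonzero term of $\Lambda(f,\ldots,f)$ with $z$ interior gives a progression in the support of $f$. Its step $n\,m(r)$ lies in $[H_0^2]$ by \eqref{size}. So $\Lambda(f,\ldots,f)$ is negligible, contradicting \eqref{count}.
\end{proof}

\subsection{Conclusion of the argument}
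We apply the minimax theorem, as in the dense model theorems of \cite{go2,rttv}. By Lemma \ref{nomodel}, a single $\Phi\in\F$ has $\langle f-g,\Phi\rangle>\eps$ for all $g:X\to[0,K\alpha]$. The choice $g=K\alpha1_{\Phi>0}$ gives
\begin{equation}\label{sep}
\langle f-K\alpha,\Phi_+\rangle>\eps.
\end{equation}
Apply Lemma \ref{reg} to $\Phi$ with $\gamma=\eps^{4C_0}$. We obtain $G=\cl(u)$, where
$$u=\lambda\D_\rho(\Phi-G)=U\D_\rho F,\qquad F:=(\Phi-G)/2,\qquad 1\le U\le\eps^{-O(1)}.$$
Every $v\in\CC(\eps^{-4C_0})$ divides $\tau$, and $(\iota y)/v$ has height at most $H^3$ for $y\in B(e,H^2)$. So Proposition \ref{gvn} applies with $\eta=\eps^4$ and $\rho'=\rho$. Since $\|F\|_\rho<\eps^{4C_0}$, it shows that
\begin{equation}\label{close}
|\langle\Phi-G,\Phi\rangle|\le2\eps^4.
\end{equation}

\emph{Step 1: $u$ is nearly constant on a random cell.}
Apply Theorem \ref{struct} to $F$ with $\eta=\eps^8/U^2$. The nilfunctions $\Psi_z$ have size $\exp((\log\frac1\delta)^{O(1)})=L^{o(1)}$. Choose $z\in B_j$ uniformly, and then run the descent that Proposition \ref{flat} provides for $\Psi_z$. This selects a chain of children of $\cc$, with substitutions $\tau,q_1t,\ldots,q_{s^2}t$ and indices $z,a_1,\ldots,a_{s^2}$. The last cell $\cc'$ has level $j+\ell$ and generator $q\tau(r)$, where $q:=\prod_iq_i$. Its points are $x+(z+\iota\pi(y))(r)$, for $y\in B_{j+\ell}$.

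Call the outcome \emph{regular} if $z$ is interior and $\cc'$ is good. Since $\cc$ is good, this has probability $1-O(Y^{-2})$. For $R:X\to\R$, put
$$\E'R:=\E_{y\in B_{j+\ell}}R(z+\iota\pi(y)).$$
For regular outcomes, $\E'f=\E_{\cc'}f$ and $\E'\nu=\E_{\cc'}\nu$. By \eqref{equi}, the point $z+\iota\pi(y)$ is uniform in $X$ up to a negligible error. By \eqref{equi} and Proposition \ref{flat}, there is a number $u'\in[-U,U]$, depending on the outcome, with
$$\E\,\E'(u-u')^2\ll\eps^8.$$

We have $q2^L\le H$, so $u/U$ is $q\tau$-cylindrical by \eqref{shift}. Shifting $y$ by $nt$ shifts $\iota\pi(y)$ by $nq\tau$. For regular outcomes, \eqref{cs} and the bound on $\|\nu-1\|_{\cc';t,t}$ therefore give $\E'(\nu-1)u^i\ll U^iY^{-C_1}$ for $i=0,1,2$. The other outcomes contribute $O(U^2/Y)$ to $\E\,\E'\nu(u-u')^2$. Hence
$$\E\,\E'(1+\nu)(u-u')^2\ll\eps^8.$$
Let $|R|\ll1+\nu$, and let $\Theta$ be $2$-Lipschitz with $\Theta(0)=0$. Cauchy--Schwarz now gives
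\begin{equation}\label{key}
\langle R,\Theta(u)\rangle=\E\big[1_{\mathrm{regular}}\,\Theta(u')\,\E'R\big]+O(\eps^4).
\end{equation}

\emph{Step 2: $G$ is close to $\Phi$, even with the weight $\nu$.}
The function $\Theta_0(u):=2u\cl(u)-\cl(u)^2$ is $2$-Lipschitz. Put
$$W:=\Phi^2-2\Phi u+\Theta_0(u)=(\Phi-G)^2+2(\Phi-G)(G-u).$$
Since $|\Phi|\le1$ and $G=\cl(u)$, the last product is nonnegative. So $W\ge(\Phi-G)^2$. Also $\langle\Phi-G,u\rangle=\lambda\|\Phi-G\|_\rho^{2^s}\ge0$, so \eqref{close} gives
$$\E W=\E(\Phi^2-G^2)-2\langle\Phi-G,u\rangle\le2\langle\Phi-G,\Phi\rangle\le4\eps^4.$$
Moreover $\langle\nu-1,W\rangle\ll\eps^4$. Indeed, Lemma \ref{orth} handles the terms $\Phi^2$ and $\Phi u$, while \eqref{key} and \eqref{mass} handle $\Theta_0(u)$. Therefore
$$\langle1+\nu,(\Phi-G)^2\rangle\le\langle1+\nu,W\rangle\ll\eps^4.$$

\emph{Step 3: the increment.}
By \eqref{sep}, Step 2 and Cauchy--Schwarz, $\langle f-K\alpha,G_+\rangle\ge\eps/2$. Apply \eqref{key} with $R=f-K\alpha$ and $\Theta(u)=\cl(u)_+$. Some regular outcome must have $\E_{\cc'}f>K\alpha$. This proves Theorem \ref{incr}.\qed

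\section{A majorant for the primes}\label{sieve-sec}

We prove Theorem \ref{major} using Brun's pure sieve. Choose a constant integer $b$, independent of $C_2$, such that $(2Y^{C_1})^{4^s}|\CC^*|^2\le Y^{b-10}$. Put
\begin{gather*}
T_0:=4^s(b+1),\qquad T:=2^{j_*}T_0,\qquad\kappa:=2\lceil5\log\log N\rceil,\\
w:=Y^b,\qquad R:=N^{1/(2\kappa T)}.
\end{gather*}
Since $T\le\delta^{-O(1)}$, we have $R>w$ and $\kappa T=L^{o(1)}$. The \emph{sieve primes} are those in $(w,R]$. In this section $D$ denotes a product of distinct sieve primes, and $\sum^*$ is restricted to $D$ with at most $\kappa$ prime factors. Define
$$\frac1\beta:={\sum_D}^*\frac{\mu(D)}D,\qquad\nu_r(x):=\beta\mathop{{\sum}^*}_{D\mid x,\ (D,r)=1}\mu(D),\qquad\nu:=\min(\nu_1,Y).$$
As $\kappa$ is even, the Bonferroni inequalities give $\nu_r\ge0$ and
$$0\le\frac1\beta-\prod_{w<p\le R}\Big(1-\frac1p\Big)\le\frac{(\log\log N)^{\kappa+1}}{(\kappa+1)!}\le(\log N)^{-2}.$$
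By Mertens' theorem, $\beta\asymp\log R/\log w$. Thus $\delta2^{-j_*}\log N\le\beta\le\log N$, and $\nu=\beta$ on the primes above $\sqrt N$. It remains to count the good cells.

\subsection{Correlation estimates}
Write $\M$ for the mean of a periodic function on $\Z$. If $i$ sieve primes divide $x$, then $\nu_r(x)\le2^i\beta$. Hence
\begin{equation}\label{moment}
\M\nu_r^n\le(\log N)^{O_n(1)}.
\end{equation}
If $n\le4^s$, $r\le N$, and $h_1,\ldots,h_n$ are distinct integers of magnitude at most $N$, then
\begin{equation}\label{corr}
\M\prod_{i\le n}\nu_r(\cdot+h_i)=1+O\big((\log N)^{O(1)}/w\big).
\end{equation}
To see this, expand the left side as a sum over $D_1,\ldots,D_n$, and compare it with $1=\beta^n\sum^*\prod_i\mu(D_i)/D_i$. Tuples that are pairwise coprime and coprime to $r$ contribute equally to both. The other tuples contribute at most
$$(\log N)^{O(1)}\Big(\sum_{p>w}p^{-2}+\sum_{p>w,\ p\mid r}p^{-1}\Big)$$
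to the second sum. They contribute to the first only if some $D_i$ is divisible by one of the $O(\log N)$ sieve primes dividing a difference of the $h_i$. For each such prime $p$, the sum of $1/\operatorname{lcm}(D_1,\ldots,D_n)$ over these tuples is at most $(\log N)^{O(1)}/p$. This proves \eqref{corr}. The exponents in \eqref{moment} and \eqref{corr} do not depend on $C_2$.

For a generator $r$ of level $j$, define the nonnegative function
$$W_{j,r}(x):=(2Y^{C_1})^{4^s}\sum_{v,v'\in\CC^*}\Big(\|\nu_r-1\|_{(x,r);v,v'}^{4^s}+\|Y^{-b}\nu_r^{b+1}\|_{(x,r);v,v'}^{4^s}\Big).$$
Since $v(r)$ and $v'(r)$ are nonzero, the $4^s$ vertices in the definition of the seminorm are distinct with all but negligible probability. By \eqref{moment}, \eqref{corr} and H\"older's inequality, each summand has mean at most $(\log N)^{O_b(1)}Y^{-b}$. For $C_2$ large, it follows that
\begin{equation}\label{Wmean}
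\M W_{j,r}\le Y^{-8}.
\end{equation}

Call a cell $(x,r)$ \emph{primitive} if no sieve prime divides both $x$ and $r$. In that case $\nu_r=\nu_1$ on $x+r\Z$. Since $0\le\nu_1-\nu\le Y^{-b}\nu_1^{b+1}$, a primitive cell with $W_{j,r}(x)<1$ is uniform.

For each $\sigma$, at most a proportion $Y^{-8}$ of the $\sigma$-children of a primitive cell fail to be primitive. Indeed, at most $\log N$ sieve primes $p$ divide $\sigma(r)$. Those that divide $r$ never divide $x+a(r)$. Each of the others does so for a proportion at most $1/p+1/H_j$ of $a\in B_j$, as one sees by varying the coefficient of $t$.

\subsection{Averages over children}
An \emph{$r$-sum of order $T'$} is an expression
$$Z(x)=\sum_D\sum_{a\bmod D}\lambda(D,a)1_{x\equiv a\ (\mathrm{mod}\ D)},$$
where $D$ is coprime to $r$ and has at most $\kappa T'$ prime factors. Its \emph{mass} is $\max_D\sum_a|\lambda(D,a)|$. Under multiplication the orders add. If the total order is at most $T$, the mass of a product is at most $3^{\kappa T}=2^{o(L)}$ times the product of the masses. Thus $W_{j,r}$ is an $r$-sum of order $T_0$ and mass $2^{o(L)}$.

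\begin{lemma}[Variance bound]\label{var}
Let $Z$ be an $r$-sum of mass at most $B$, and let $\overline Z(x):=\E_{a\in B_j}Z(x+a(r))$. Then $\M(\overline Z-\M Z)^2\ll B^2(\log N)^3/H_j$.
\end{lemma}

\begin{proof}
By convexity it suffices to treat $\E_{n\in[H_j]}Z(x+nr)$. Let $g:=(D,D')$. The covariance in $x$ of the events $x+nr\equiv a\pmod D$ and $x+n'r\equiv a'\pmod{D'}$ is
$$\frac{g1_{(n-n')r\equiv a-a'\ (\mathrm{mod}\ g)}-1}{DD'}.$$
Since $(g,r)=1$, its average over $n$ is $O(g/(H_jDD'))$. Finally,
$$\sum_{D,D'}\frac{(D,D')}{DD'}\le\prod_{p\le R}\Big(1+\frac3p\Big)\ll(\log N)^3.\qedhere$$
\end{proof}

\begin{proposition}\label{tree}
For each generator $r$ of level $j$ there is a nonnegative $r$-sum $Z_{j,r}$, of order $2^{j_*-j}T_0$, mass at most $H_j$ and mean at most $Y^{-4}$, such that $Z_{j,r}(x)\ge1$ whenever the cell $(x,r)$ is primitive but not good.
\end{proposition}

\begin{proof}
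For $j=j_*$ take $W_{j,r}$. For $j<j_*$ we use downward induction. Write $Z_\sigma:=Z_{j+1,\sigma(r)}$; this is an $r$-sum because $r\mid\sigma(r)$. Put
$$Z_{j,r}:=W_{j,r}+4Y^4\sum_\sigma(\overline Z_\sigma-\M Z_\sigma)^2,$$
where $\sigma$ runs over the at most $H_{j+1}^L$ substitutions of level $j$. The order is as claimed, and the mass is at most $2^{o(L)}H_{j+1}^{L+2}\le H_j$. By \eqref{Wmean} and Lemma \ref{var}, the mean is at most
$$Y^{-8}+2^{o(L)}H_{j+1}^{L+2}/H_j\le Y^{-4}.$$

Let $(x,r)$ be primitive but not good. If it is not uniform, then $W_{j,r}(x)\ge1$. Otherwise, for some $\sigma$, a proportion at least $Y^{-2}-Y^{-8}$ of its $\sigma$-children are primitive but not good. Then $\overline Z_\sigma(x)-\M Z_\sigma\ge Y^{-2}/2$. In both cases $Z_{j,r}(x)\ge1$.
\end{proof}

Every cell of level $0$ is primitive, and the moduli in $Z_{0,2^L}$ are at most $R^{\kappa T}=\sqrt N$. So the proportion of $x\in[N]$ for which $(x,2^L)$ is not good is at most
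$$\E_{x\in[N]}Z_{0,2^L}(x)\le Y^{-4}+H_0N^{-1/2}\le Y^{-2}.$$
This proves Theorem \ref{major}.\qed

\appendix

\section{Recurrence for polynomials of large degree}\label{app}

Here we prove Lemma \ref{schmidt}. The methods are classical (see \cite[Chapter 5]{va}, \cite{sc} and \cite[Appendix A]{gt4}), but we must keep track of the degree. The notation is independent of the rest of the paper, all constants are absolute, and $\|\cdot\|$ is the distance to $\Z$.

For a real polynomial $p$, put $S_Q(p):=\E_{q\in[Q]}\exp(2\pi ip(q))$. We use Vinogradov's mean value theorem with explicit constants (\cite{vi}, \cite[Chapter VI]{ka}). For integers $E\ge2$ and $l,Q\ge1$, and $b:=El+E^2$, it gives
\begin{equation}\label{vmvt}
\int_{[0,1]^E}\Big|S_Q\Big(\sum_{j=1}^E\alpha_jq^j\Big)\Big|^{2b}d\alpha\le\exp((El)^{O(1)})\,Q^{-\frac12E(E+1)(1-(1-1/E)^l)}.
\end{equation}

\begin{lemma}[Large Weyl sums]\label{weyl}
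Let $0<\theta\le1/100$, $0<\gamma\le1/2$ and $Q\ge\gamma^{-(E/\theta)^C}$, with $C$ large. Let $p(q)=\sum_{j=1}^E\alpha_jq^j$ have $|S_Q(p)|\ge\gamma$. Then there is an integer $1\le q_1\le Q^{3\theta}$ such that $p(q_1q)$ is within $Q^{-\theta}$ of a polynomial in $q\Z[q]$ on the range $1\le q\le Q^{1-16\theta}$.
\end{lemma}

\begin{proof}
Put $Z:=Q^\theta$. It exceeds each quantity $\gamma^{-(E/\theta)^{O(1)}}$ below. For $y\in[Q/Z]$, consider the box in $(\R/\Z)^E$ centred at the nonconstant coefficients of $p(q+y)$, with $j$th radius $\gamma Q^{-j}/(100E)$. On this box $|S_Q|\ge\gamma/2$.

Apply \eqref{vmvt} with $l=\lceil E\log(E^2/\theta)\rceil$. The union of the boxes has measure at most $Z^2/8$ times that of one box, so some point lies in at least $4Q/Z^3$ of them. Among the corresponding $y$ there are positive differences $u_1\le Z^2$ and $u_2\in[Q/Z^3,Q/Z]$.

Let $u=y-y'$ be either difference, and let $2\le j\le E$. The coefficient of $q^{j-1}$ in $p(q+y)-p(q+y')$ is within $Q^{1-j}$ of an integer. It equals $\sum_{i\ge j}c_{ji}u\alpha_i$, where the $c_{ji}$ are integers with $c_{jj}=j$ and $|c_{ji}|\le E2^EQ^{i-j}$. This triangular matrix has determinant $E!$, and the $(j,i)$ entry of its adjugate has magnitude at most $\exp(O(E^2))Q^{i-j}$. Hence
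$$\|E!\,u\alpha_j\|\le\tfrac12ZQ^{1-j}.$$
Put $q_1:=E!\,u_1\le Z^3$. Then $u_2\|q_1\alpha_j\|\le1/2$, so
$$u_2\|q_1\alpha_j\|=\|u_1E!\,u_2\alpha_j\|\le Z^3Q^{1-j}.$$
Thus $\|q_1\alpha_j\|\le Z^6Q^{-j}$ for $j\ge2$.

Split all but $O(Q/Z^7)$ elements of $[Q]$ into progressions of step $q_1$ and length $\lfloor Q/Z^{10}\rfloor$. On each of them, the nonlinear part of $p$ varies by $O(E^2Z^{-4})$ modulo $1$. Summing a geometric series gives $\|q_1\alpha_1\|\le Z^{11}/Q$.

Let $a_j$ be the integer nearest to $q_1\alpha_j$. For $q\le Q/Z^{16}$, the number $p(q_1q)$ differs from $\sum_ja_jq_1^{j-1}q^j$ by at most $\sum_jZ^{11}(q_1q/Q)^j\le1/Z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{schmidt}]
Write $\vec p=(p_1,\ldots,p_n)$. Put $W:=\lceil(10n/\eta)^4\rceil$, $\gamma:=\frac14(2W+1)^{-n}$ and $\theta:=1/(100n)$. The function $\varphi(x):=\prod_i\cos^{2W}(\pi x_i)$ has nonnegative Fourier coefficients, supported in $[-W,W]^n$ and summing to $1$, with $\hat\varphi(0)\ge4\gamma$. If some $\|x_i\|>\eta$, then $\varphi(x)\le\exp(-W\eta^2)\le\gamma$.

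Let $Q_0:=\lceil\eta^{-(nE)^C}\rceil$ with $C$ large, and suppose that no $q\le Q_0$ works. For $i=0,\ldots,n+1$ we construct linearly independent integer vectors $\xi_1,\ldots,\xi_i\in[-W,W]^n$; the last step is absurd. We also maintain positive integers $b_i,Q_i$ with $b_iQ_i\le Q_0$ and $Q_i\ge Q_0^{1-20\theta i}$, such that each $\xi_l\cdot\vec p(b_iq)$, $l\le i$, is within $Q_0^{-\theta/2}$ of a polynomial in $q\Z[q]$ on $[Q_i]$. Start with $b_0=1$.

Given the data for some $i\le n$, let $\Delta\le(nW)^n$ be the magnitude of a nonzero $i\times i$ minor of $\xi_1,\ldots,\xi_i$, with $\Delta=1$ if $i=0$. Put $Q:=\lfloor Q_i/\Delta\rfloor\ge Q_0^{1/2}$. If an integer vector $\xi\in[-W,W]^n$ lies in the span of the $\xi_l$, then by Cramer's rule $\Delta\xi$ is an integer combination of them, with coefficients of magnitude at most $(nW)^n$. A polynomial in $q\Z[q]$ is divisible by $\Delta$ at multiples of $\Delta$. So $\|\xi\cdot\vec p(b_i\Delta q)\|\le1/4$ for $q\in[Q]$.

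Such $\xi$ therefore contribute nonnegatively to
$$\sum_\xi\hat\varphi(\xi)\operatorname{Re}S_Q(\xi\cdot\vec p(b_i\Delta q))=\E_{q\in[Q]}\varphi(\vec p(b_i\Delta q))\le\gamma,$$
and $\xi=0$ contributes at least $4\gamma$. Hence some $\xi_{i+1}$ outside the span has $|S_Q(\xi_{i+1}\cdot\vec p(b_i\Delta q))|\ge\gamma$. Take $q_1$ from Lemma \ref{weyl}, and put $b_{i+1}:=b_i\Delta q_1$ and $Q_{i+1}:=\lfloor Q^{1-16\theta}\rfloor$. Then $Q_{i+1}\ge Q_iQ_0^{-20\theta}$, and $\xi_{i+1}$ has the required property. The earlier vectors keep it, because $\Delta q_1Q_{i+1}\le Q_i$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{as} D. Altman, M. Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.
\bibitem{be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.
\bibitem{bl} V. Bergelson, A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.
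\bibitem{bgs} B. Bychawski, B. G{\l}owacki, I. Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.
\bibitem{cfz} D. Conlon, J. Fox, Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015), 733--762.
\bibitem{fu} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.
\bibitem{go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.
\bibitem{go2} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. 42 (2010), 573--606.
\bibitem{gt} B. Green, T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.
\bibitem{gt4} B. Green, T. Tao, \emph{New bounds for Szemer\'edi's theorem, II}, in: Analytic Number Theory, Cambridge Univ. Press, 2009, 180--204.
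\bibitem{lin} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.
\bibitem{orb} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.
\bibitem{hk} B. Host, B. Kra, \emph{A point of view on Gowers uniformity norms}, New York J. Math. 18 (2012), 213--248.
\bibitem{ka} A. A. Karatsuba, \emph{Basic Analytic Number Theory}, Springer, 1993.
\bibitem{le} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.
\bibitem{lss} J. Leng, A. Sah, M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.
\bibitem{lss2} J. Leng, A. Sah, M. Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.
\bibitem{oa} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026, github.com/openai/math.
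\bibitem{pe} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020), e16.
\bibitem{pp} S. Peluse, S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).
\bibitem{pr} S. Prendiville, \emph{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. 2017:5.
\bibitem{rttv} O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan, \emph{Dense subsets of pseudorandom sets}, FOCS 2008, 76--85.
\bibitem{sa} A. S\'ark\"ozy, \emph{On difference sets of sequences of integers, I}, Acta Math. Acad. Sci. Hungar. 31 (1978), 125--149.
\bibitem{sc} W. M. Schmidt, \emph{Small Fractional Parts of Polynomials}, CBMS Regional Conference Series 32, Amer. Math. Soc., 1977.
\bibitem{sw} X. Shao, M. Wang, \emph{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, preprint, 2025.
\bibitem{sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.
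\bibitem{tz} T. Tao, T. Ziegler, \emph{The primes contain arbitrarily long polynomial progressions}, Acta Math. 201 (2008), 213--305.
\bibitem{tz2} T. Tao, T. Ziegler, \emph{Narrow progressions in the primes}, in: Analytic Number Theory, Springer, 2015, 357--379.
\bibitem{tw} J. Ter\"av\"ainen, M. Wang, \emph{On the Green--Tao theorem for sparse sets}, arXiv:2603.09281.
\bibitem{va} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge Univ. Press, 1997.
\bibitem{vi} I. M. Vinogradov, \emph{The Method of Trigonometrical Sums in the Theory of Numbers}, Interscience, 1954.
\end{thebibliography}

\end{document}
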